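\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\Beta}{\mathrm{Beta}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\GSE}{F_{\mathrm{GSE}}}
\newcommand{\GOE}{F_{\mathrm{GOE}}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}
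\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Baik--Rains transition for the half-space beta random walk]{The Baik--Rains transition for a biased random walk in beta distributed random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a random walk on the nonnegative integers whose probabilities to step up are independent $\Beta(\alpha,\beta)$ variables, resampled at every time, except next to the origin where they are $\Beta(\alpha,\eta)$. Barraquand and Rychnovsky solved the case $\alpha=\beta$ and asked whether, for a biased walk, the parameter $\eta$ drives a phase transition of the return probability. We show that it does for all $\alpha>\beta$, and we compute the critical point and the exponential decay rate. Above the critical point the logarithm of the return probability has Gaussian fluctuations. When $\alpha+\beta\ge1$, we prove that they are Tracy--Widom GOE at the critical point and Tracy--Widom GSE below it, and we obtain the half-space Airy processes in the critical window. The proof uses no exact formula for the model. It shows that a Pfaffian built from stationary solutions is an approximate martingale.
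\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Take a nearest-neighbour random walk on the nonnegative integers, with transition probabilities drawn independently at every site and every time. If the walk is biased away from the origin, the probability of finding it there at a late time is exponentially small. This rare event can happen in two ways. The walk may stay close to the boundary, or it may make a long excursion through the most favourable parts of the environment. Which one prevails depends on how strongly the boundary attracts the walk. Kardar \cite{Kardar} predicted such a depinning transition for directed polymers. For last passage percolation, Baik and Rains \cite{BR} proved that the fluctuations are Gaussian in the pinned phase, Tracy--Widom GOE at the critical point, and Tracy--Widom GSE in the unpinned phase.

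Tracy--Widom statistics were found in random walks in random environment (RWRE) by Barraquand and Corwin \cite{BC}, who solved the model on $\Z$ with beta distributed transition probabilities. Barraquand and Rychnovsky \cite{BRy} then solved a half-space version with symmetric $\Beta(\mu,\mu)$ weights. There the return probability decays like $t^{-1/2}$, and the boundary parameter only changes a gamma distributed prefactor. They asked whether a phase transition appears when the weights are not symmetric, and pointed out that the model may then fail to be integrable \cite[Section 1.6]{BRy}.

In this paper we find the transition and its limit laws. The proof has two ingredients.
\begin{enumerate}
\item The quenched distribution function of the walk solves a polymer recurrence with a product stationary measure, even in the presence of a bias. This locates the critical point and solves the pinned phase.
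\item The Pfaffian which describes the conjectured scaling limit can be evaluated on the discrete model, and stationarity makes it an approximate martingale. This gives the random matrix limits.
\end{enumerate}

\subsection{A biased RWRE on the nonnegative integers}

\begin{definition}\label{def:model}
Let $\alpha>\beta>0$ and $\eta>0$. Let $(W_{t,x})_{t\in\Z,\,x\ge1}$ be independent, with
\[
W_{t,x}\sim\Beta(\alpha,\beta)\ \text{ for }x\ge2,\qquad W_{t,1}\sim\Beta(\alpha,\eta).
\]
The walk starts from $X(0)=0$. From $x\ge1$ at time $t$, it moves to $x+1$ with probability $W_{t,x}$ and to $x-1$ otherwise. From $0$ it moves to $1$. We write $\mathsf P$ for its law given the environment, and $\PP,\E$ for the law of the environment. The return probability is
\[
\mathsf p_n=\mathsf P(X(2n)=0).
\]
\end{definition}

Taking $\alpha=\beta$ would give the model of \cite{BRy}. With $\psi$ the digamma function, set
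\[
f(z)=2\psi(z)-\psi(z+\alpha)-\psi(z-\beta),\qquad z>\beta .
\]
We have
\[
f'(z)=\int_0^\infty\frac{ye^{-zy}}{1-e^{-y}}\,(2-e^{-\alpha y}-e^{\beta y})\,dy .
\]
The last factor is positive on an interval $(0,y_0)$ and negative afterwards, so $e^{zy_0}f'(z)$ has a positive derivative. Also $f'$ is negative near $\beta$ and positive for large $z$. Hence $f$ has a unique critical point $\theta$, and $f''(\theta)>0$. We define
\[
\sigma=\big(f''(\theta)/2\big)^{1/3},\qquad v=\psi'(\theta)-\psi'(\theta+\alpha)=\psi'(\theta-\beta)-\psi'(\theta).
\]
The Tracy--Widom laws are normalized as in \cite{BR,BBCS}. If $\mathcal B_r$ has kernel $\mathrm{Ai}(x+y+r)$ on $L^2(0,\infty)$, then $\GOE(r)=\det(\Id-\mathcal B_r)$ and $\GSE(r)=\frac12\det(\Id-\mathcal B_r)+\frac12\det(\Id+\mathcal B_r)$.

\begin{theorem}\label{thm:main}
Let $\alpha>\beta>0$, $\eta>0$ and $r\in\R$.
\begin{enumerate}
\item If $\eta<\theta$ and $\alpha+\beta\ge1$, then
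\[
\lim_{n\to\infty}\PP\left(\frac{\log\mathsf p_n-nf(\theta)}{\sigma n^{1/3}}\le r\right)=\GSE(r).
\]
\item If $\eta=\theta$ and $\alpha+\beta\ge1$, the same probability converges to $\GOE(r)$.
\item If $\eta>\theta$, then $(\log\mathsf p_n-nf(\eta))/\sqrt{nf'(\eta)}$ converges in law to a standard Gaussian.
\end{enumerate}
\end{theorem}

\begin{remark}
For all $\alpha>\beta>0$, we have $n^{-1}\log\mathsf p_n\to f(\max(\eta,\theta))$ in probability. For $\eta\le\theta$ the lower bound is Lemma \ref{lem:lower}, and the upper bound follows from (3) since $\mathsf p_n$ is stochastically increasing in $\eta$. The transition is therefore of second order. For example, when $(\alpha,\beta)=(2,1)$ we have $f(z)=\frac1{z-1}-\frac1z-\frac1{z+1}$ and $\theta\approx4.44$.
\end{remark}

\subsection{The critical window}
For $\varpi\in\R$, let $(\cA^\varpi(Y))_{Y\ge0}$ be the top curve of the half-space Airy line ensemble with parameter $\varpi$, minus $Y^2$ \cite{DY}. Its finite-dimensional distributions are the crossover laws of \cite{BBCS}. The distribution function of $\cA^\varpi(0)$ equals $\GOE$ at $\varpi=0$ and tends to $\GSE$ as $\varpi\to+\infty$ \cite{BR}. So the next result contains Theorem \ref{thm:main}(2).

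\begin{theorem}\label{thm:window}
Assume $\alpha+\beta\ge1$. Fix $\varpi\in\R$ and let $\eta=\theta-\varpi/(\sigma n^{1/3})$. For $Y\ge0$ put $k=\lfloor Y\sigma^2n^{2/3}/v\rfloor$. Then, in the sense of finite-dimensional distributions in $Y$,
\[
\frac{\log\mathsf P(X(2n)\le2k)-nf(\theta)-k\big(\psi(\theta+\alpha)-\psi(\theta-\beta)\big)}{\sigma n^{1/3}}\ \Longrightarrow\ \cA^\varpi(Y).
\]
\end{theorem}

\subsection{Earlier results and origin of the method}
The Baik--Rains transition is known for solvable last passage and growth models \cite{BR,BBCS,DZ,Chen}, for the log-gamma polymer and the KPZ equation \cite{IMS}, and for ASEP and the six-vertex model \cite{He}. These works rest on exact finite-time distribution formulas. Other models have been reached by first passing to the KPZ equation, see for instance \cite{Yang}. We know of no earlier proof of the transition for an RWRE, and of no finite-time distribution formula for the model of Definition \ref{def:model}.

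The stationary structure of the beta RWRE on $\Z$ is due to Bal\'azs, Rassoul-Agha and Sepp\"al\"ainen \cite{BRS}, see also \cite{CN}. Boundary weights that preserve a product measure are familiar from the log-gamma polymer \cite{BC2}. Our fluctuation bounds use the exponential identity of Rains and Emrah--Janjigian--Sepp\"al\"ainen \cite{Rains,EJS}, which was applied to polymers in \cite{LS}.

Formulas in terms of a random walk hitting the height function come from Matetski, Quastel and Remenik \cite{MQR} and, in a half-space, from Zhang \cite{Zhang}. For TASEP and polynuclear growth, such determinants solve the Kolmogorov equation exactly because a local move changes the kernel by a rank one operator \cite{NQR,MQR2}. We use an approximate version of that mechanism. In our model the kernel is a martingale in the bulk by stationarity, and its increments are nearly of rank one by a boundary Harnack inequality. The main difficulty is at the wall. There the kernel involves two walks, and the boundary weight preserves the law of only one. The error cancels by antisymmetry, and because two variances agree at $\theta$.

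\subsection{Further questions}
We do not prove Theorem \ref{thm:main}(1),(2) or Theorem \ref{thm:window} when $\alpha+\beta<1$. The restriction is used only for log-concavity in Lemma \ref{lem:killed}(b), and we expect it to be unnecessary. It would also be interesting to treat a general law for $W_{t,1}$, in which case we do not expect an explicit critical point. Whether the biased model has exact finite-time formulas remains open.

\subsection{Outline}
Section \ref{sec:stat} contains the consequences of stationarity, including Theorem \ref{thm:main}(3). Section \ref{sec:hit} states the formulas for the limiting objects, which are derived from known kernels in Appendix \ref{sec:app}. Section \ref{sec:mart} is the martingale argument. Section \ref{sec:end} completes the proofs. Constants $c,C>0$ may change from line to line, and we omit the rounding of coordinates to the lattice.

\section{Stationary solutions}\label{sec:stat}

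\subsection{The distribution function as a polymer}
A \emph{vertex} is a point $p=(t,x)$ with $t+x$ even, and the \emph{wall} is the line $x=0$. Put $M(t,x)=\mathsf P(X(t)\le x)$, so that $M(0,x)=1$ and $\mathsf p_n=M(2n,0)$. Conditioning on the last step gives
\begin{equation}\label{eq:rec}
M(t,x)=\begin{cases}\omega_pM(t-1,x-1)+(1-\omega_p)M(t-1,x+1),&x\ge1,\\ \omega_pM(t-1,1),&x=0.\end{cases}
\end{equation}
Here $\omega_p=W_{t-1,x+1}\sim\Beta(\alpha,\beta)$ if $x\ge1$, and $\omega_p=1-W_{t-1,1}\sim\Beta(\eta,\alpha)$ if $x=0$. These weights are independent.

Let $Z(p,p')$ be the sum, over lattice paths from $p$ to a later vertex $p'$, of the product of the coefficients in \eqref{eq:rec}. Let $Z^+$ be the same sum over paths that avoid the wall except possibly at their endpoints. The \emph{full-space} model uses the first line of \eqref{eq:rec} for all $x\in\Z$, with new independent weights at $x\le0$. Its partition function is $Z^\Z$.

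\subsection{The Burke property}
For $z>\beta$, let $I_z\sim\Beta(z,\alpha)$ and $1/J_z\sim\Beta(z-\beta,\beta)$. Then
\[
f(z)=\E\log I_z+\E\log J_z,\qquad f'(z)=\Var\log I_z-\Var\log J_z ,
\]
and both variances equal $v$ at $z=\theta$.

A \emph{cut} is a sequence of vertices along which $x$ increases by $1$ and $t$ changes by $\pm1$ at each step. For each edge of a cut, consider the value of $M$ at the later endpoint divided by its value at the earlier one. We call $M$ \emph{$z$-stationary} on the cut if these ratios are independent, distributed as $J_z$ where $t$ increases with $x$ and as $I_z$ where $t$ decreases.

\begin{lemma}[\cite{BRS,CN}]\label{lem:burke}
Let $p=(t,x)$ and $p_\pm=(t-1,x\pm1)$. If $M$ is $z$-stationary on $(p_-,p,p_+)$, then $M(p)=\omega M(p_-)+(1-\omega)M(p_+)$, where $\omega\sim\Beta(\alpha,\beta)$ is independent of $M(p_-)/M(p_+)\sim\Beta(z-\beta,\alpha+\beta)$.
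\end{lemma}
\begin{proof}
The pair $(r,m)=(M(p_-),M(p))/M(p_+)$ has density proportional to $r^{z-\beta-1}(1-m)^{\alpha-1}(m-r)^{\beta-1}$ on $0<r<m<1$. Substitute $m=1-\omega(1-r)$.
\end{proof}

The ratio $M(p_-)/M(p_+)$ has the same law if the cut passes through $(t-2,x)$ instead of $p$. So the first line of \eqref{eq:rec} preserves $z$-stationarity. The second line produces an independent ratio distributed as $I_\eta$. \emph{Thus, if $\eta>\beta$, the half-space recurrence preserves $\eta$-stationarity.}

Let $M_z$ be a full-space solution started from $z$-stationary data on an early cut. We use the same weights for all $z$. By linearity and positivity,
\begin{equation}\label{eq:compare}
Z^\Z(p,p')\le M_z(p')/M_z(p).
\end{equation}
The mean of $\log M_z(p')-\log M_z(p)$ is $\mu_z(p'-p)$, where
\[
\mu_z(t,x)=\tfrac t2f(z)+\tfrac x2\big(\psi(z+\alpha)-\psi(z-\beta)\big).
\]
We will use the expansion
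\begin{equation}\label{eq:mu}
(\mu_{\theta+u}-\mu_\theta)(t,x)=t\,\mathsf a(u)+x\,\mathsf b(u),\qquad\mathsf a(u)=\tfrac12\sigma^3u^2+O(u^3),\quad\mathsf b(u)=-vu+O(u^2).
\end{equation}
A bar denotes normalization at $\theta$: $\bar M(p)=M(p)e^{-\mu_\theta(p)}$ and $\bar Z(p,p')=Z(p,p')e^{-\mu_\theta(p'-p)}$.

\subsection{The pinned phase}
\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $\widetilde M$ solve \eqref{eq:rec} in $\{0\le x\le t\}$, with $\widetilde M(0,0)=1$ and with ratios $J^{(1)},J^{(2)},\dots$ along the ray $x=t$ that are independent copies of $J_\eta$. By stationarity, the ratios from $(n,n)$ to $(2n,0)$ are independent copies $I^{(1)},\dots,I^{(n)}$ of $I_\eta$. Hence
\begin{equation}\label{eq:twosums}
\log\widetilde M(2n,0)=\sum_{i\le n}\log J^{(i)}+\sum_{i\le n}\log I^{(i)},
\end{equation}
which is $nf(\eta)+o(n)$ in probability.

Put $Z_n=Z((0,0),(2n,0))$. Since $J_\eta\ge1$, we have $Z_n\le\mathsf p_n\le\widetilde M(2n,0)$. Splitting paths at their first visit to the wall after leaving the ray gives
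\[
\widetilde M(2n,0)=\sum_{k=1}^nF_k\,Z((2k,0),(2n,0)),
\]
where $F_k$ is the weight up to that visit. As $\theta<\eta$, we may couple so that the ratios of $M_\theta$ on the ray are larger than those of $\widetilde M$. Then $F_k\le M_\theta(2k-1,1)/M_\theta(0,0)$. The logarithm of this bound is a sum of two random walks with exponential moments, so $\limsup k^{-1}\log F_k\le f(\theta)$ almost surely.

By Kingman's theorem, $k^{-1}\log Z_k$ converges almost surely to a constant $\phi$, and so does $k^{-1}\log Z((-2k,0),(0,0))$. The decomposition then gives $f(\eta)\le\max(\phi,f(\theta))$. Since $f(\eta)>f(\theta)$, we get $\phi>f(\theta)$. Using $Z_n\ge Z_kZ((2k,0),(2n,0))$, we conclude that
\[
1\le\widetilde M(2n,0)/\mathsf p_n\le\sum_{k\ge1}F_k/Z_k<\infty .
\]
By \eqref{eq:twosums}, $\sum\log I^{(i)}=\log\mathsf p_n-\sum\log J^{(i)}+O(1)$, and the two terms on the right are independent. Center, divide by $\sqrt n$ and take characteristic functions. The limit for $\log\mathsf p_n$ is Gaussian with variance $\Var\log I_\eta-\Var\log J_\eta=f'(\eta)$.
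\end{proof}

\subsection{Fluctuation bounds}
Let $G_u=\log M_{\theta+u}-\mu_{\theta+u}$, and let $u_0>0$ be a small constant.

\begin{lemma}\label{lem:osc}
Consider a box of duration $N$ and width $D\ge\max(1,N^{2/3})$. If $|u|\le\min(u_0,D/N)$, the oscillation of $G_u$ over the box satisfies $\E\osc G_u\le C\sqrt D$.
\end{lemma}
\begin{proof}
We claim that if $p'-p=(t,x)$ with $t\ge0$, and $0<s\le u_0$, then
\begin{equation}\label{eq:mgf}
\E e^{s(G_u(p')-G_u(p))}\le2\exp\big(Cs^2(|x|+|u|t)+Cs^3t\big).
\end{equation}
If $|x|\ge t$, the two vertices lie on a cut and this is a bound for a sum of independent variables.

Otherwise consider the quadrant issuing forward from $p$, with value $1$ at $p$. Give its two boundary rays independent ratios $J_{z+s}$ and $I_z$. Write the solution at $p'$ as a product of ratios along the $J$-ray and then along a segment parallel to the $I$-ray. Weighting by the $s$-th power of the first product turns $J_{z+s}$ into $J_z$, which makes the solution stationary. So the $s$-th moment of the solution at $p'$ is
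\[
(\E J_{z+s}^s)^{(t+x)/2}(\E I_z^s)^{(t-x)/2}=\exp\int_z^{z+s}\mu_{z'}(t,x)\,dz' .
\]
This is the identity of \cite{Rains,EJS}. Now $M_{\theta+u}(p')/M_{\theta+u}(p)$ is the sum of the contributions of the two rays, and each contribution depends on the ratios along one ray only. Bound the first using $z=\theta+u-s$ and the second using $z=\theta+u$. With \eqref{eq:mu}, this gives \eqref{eq:mgf}.

Divide the box dyadically into $4^k$ cells at level $k$, and pick an earliest vertex in each nonempty cell. By \eqref{eq:mgf}, the increment of $G_u$ from the vertex of a cell to that of a subcell has an exponential upper tail on the scale $2^{-k/3}\sqrt D+1$. There are $O(\log(2+D))$ levels, so chaining gives $\E\max(G_u-G_u(p_{\rm bot}))\le C\sqrt D$, where $p_{\rm bot}$ is the vertex picked at level $0$. Picking latest vertices gives $\E\max(G_u(p_{\rm top})-G_u)\le C\sqrt D$. The oscillation is the sum of these two maxima minus the centered variable $G_u(p_{\rm top})-G_u(p_{\rm bot})$.
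\end{proof}

From now on, $\eps=1/(\sigma n^{1/3})$. A vertex $(t,x)$ has \emph{macroscopic coordinates}
\[
T=\sigma^3\eps^3t/2,\qquad Y=v\eps^2x/2 ,
\]
so that $t=2n$ corresponds to $T=1$. By \eqref{eq:compare} and \eqref{eq:mu}, for $|\eps\gamma|\le u_0$,
\begin{equation}\label{eq:tilt}
\eps\log\bar Z^\Z(p,p')\le\eps\osc G_{\eps\gamma}+C\gamma^2(T'-T)-2\gamma(Y'-Y),
\end{equation}
where the oscillation is over any box containing $p$ and $p'$. For a box of macroscopic duration $s$ and width $\Delta\ge\max(1,|\gamma|)$, Lemma \ref{lem:osc} gives $\E[\eps\osc G_{\eps\gamma}]\le C_s\sqrt\Delta$.

\begin{lemma}\label{lem:upper}
There is $c>0$, depending only on $\alpha$ and $\beta$, such that for each $s>0$
\[
\sup_{p,p':\ 0\le T\le T'\le s}\Big(\eps\log\bar Z^\Z(p,p')+c(Y-Y')^2/s-|Y'|\Big)
\]
is bounded above in probability as $\eps\to0$.
\end{lemma}
\begin{proof}
In \eqref{eq:tilt} take $\gamma\in\{0,\pm1,\pm2,\pm4,\dots\}$ nearest to a small multiple of $(Y'-Y)/s$. This is allowed, since $\bar Z^\Z=0$ unless $|Y'-Y|\le Cs/\eps$. The last two terms are then at most $C_s-2c(Y-Y')^2/s$. Use the box $[0,s]\times[-\Delta,\Delta]$, with $\Delta$ a power of $2$ comparable to $1+|Y'|+|Y-Y'|$. For each $\Delta$ there are $O(1+\log\Delta)$ relevant values of $\gamma$. For any $c'>0$, the probability that $\eps\osc G_{\eps\gamma}>m+c'\Delta$ for one of them is at most $C_s(1+\log\Delta)\sqrt\Delta/(m+c'\Delta)$. The sum over $\Delta$ tends to $0$ as $m\to\infty$. Taking $c'$ small proves the lemma.
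\end{proof}

The next lemma says that leaving or reaching the wall costs no more than a typical fluctuation.

\begin{lemma}\label{lem:lower}
Uniformly for $\eta$ in compact subsets of $(0,\infty)$,
\[
\lim_{\lambda\to\infty}\limsup_{N\to\infty}\max_{0\le x,x'\le N^{2/3}}\PP\Big(\log\bar Z^+((0,x),(N,x'))\le-\lambda N^{1/3}\Big)=0 .
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: one scale.} Let $D=\lambda N^{2/3}$, with $\lambda$ large and $D/N$ small. Let $p'=(N,y')$ and $|y-y'|\le10D$. Consider the tube of half-width $D$ around the segment from $(0,y)$ to $p'$, in the full-space model. We show that, with probability at least $1-C\lambda^{-1/2}$, there is a vertex $p$ at time $0$ such that the paths from $p$ to $p'$ inside the tube have normalized weight at least $\exp(-C\lambda^2N^{1/3})$.

Choose $u=O(D/N)$ with $N\mathsf a'(u)+(y'-y)\mathsf b'(u)=0$. Expand $M_{\theta+u}(p')$ backwards in time, until the path reaches time $0$ or leaves the tube. If it leaves at $p$, then \eqref{eq:mu} gives
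\[
(\mu_{\theta+u'}-\mu_{\theta+u})(p'-p)\le CN(u'-u)^2-cD|u'-u|\le-c\lambda^2N^{1/3}
\]
for $u'=u\pm cD/N$, where the sign depends only on the side of the exit. With probability at least $1-C\lambda^{-1/2}$, the three fields $G_u,G_{u'}$ oscillate by at most $\lambda N^{1/3}$ on the tube and its boundary. Apply \eqref{eq:compare} with $z=\theta+u'$. The exits account for a fraction at most $CN\exp((2\lambda-c\lambda^2)N^{1/3})\le1/2$ of $M_{\theta+u}(p')$. So one of the $O(D)$ vertices at time $0$ accounts for a fraction at least $c/D$. Since $|(\mu_{\theta+u}-\mu_\theta)(p'-p)|\le C\lambda^2N^{1/3}$ on the tube, the claim follows.

\textbf{Step 2: all scales.} Let $N_j=2^{-j}N$, and choose $j_*$ with $N_{j_*}\asymp N^{1/4}$. Starting from the middle, divide each half of $[0,N]$ into stages of lengths $N_2,\dots,N_{j_*}$, which leaves an end piece of length $N_{j_*}$. For a stage of length $N_j$ set
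\[
\lambda_j=\lambda\,2^{j/10},\qquad D_j=\lambda_jN_j^{2/3}.
\]
Then $D_j/N_j\le C\lambda N^{-1/120}$, and consecutive $D_j$ differ by a factor at most $3/2$.

Go backwards in time from $(N,x')$, first along a fixed path to position $x'+4D_{j_*}$. In each stage apply Step 1 from the current vertex, with target $x'+4D_j$ in the later half and $x+4D_j$ in the earlier half. The current vertex depends only on later weights, and no tube meets the wall. Finish along a single path to $(0,x)$. The failure probability is at most $C\sum\lambda_j^{-1/2}\le C\lambda^{-1/2}$. The stages cost at most $C\sum\lambda_j^2N_j^{1/3}\le C\lambda^2N^{1/3}$, and the end pieces cost $O(N^{1/4})$ in probability.
\end{proof}

\section{Hitting formulas for the limiting processes}\label{sec:hit}

Let $\cL$ be the directed landscape \cite{DOV}. Let $\cL^{-\varpi}$ be the half-space directed landscape of \cite{DZ}, whose parameter has the opposite sign to ours. Both are continuous. For $T$ in a bounded interval, both satisfy
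\begin{equation}\label{eq:shape}
\big|\cL(Y,0;Y',T)+(Y-Y')^2/T\big|\le\mathfrak c\,T^{1/3}\log^2\big(2+(2+|Y|+|Y'|)/T\big)
\end{equation}
with a random $\mathfrak c<\infty$, by \cite[Corollary 10.7]{DOV} and \cite[Theorem 1.6]{DZ}. We treat two settings in parallel; the second is needed only for the unpinned phase.
\begin{itemize}
\item \emph{Half-space:} $\cA_T(Y)=\cL^{-\varpi}(0,0;Y,T)$ for $Y\ge0$. Thus $\cA_1$ has the law of $\cA^\varpi$.
\item \emph{Full-space:} $\cA_T(Y)=\max_{Y'}\big(\cL(Y,0;Y',T)+\mathsf g(Y')\big)$ for $Y\in\R$, where $\mathsf g$ is a fixed function equal to $-\infty$ outside a finite set. Here we set $\varpi=0$.
\end{itemize}
We use upper semicontinuous functions $h$ with values in $[-\infty,\infty)$, and the topology of local convergence of hypographs \cite{MQR}. In it, $h_k\to h$ if $\limsup h_k(Y_k)\le h(Y)$ whenever $Y_k\to Y$, and $h_k(Y_k)\to h(Y)$ for at least one such sequence. For $m\in\R$ and $\kappa>0$, the set
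\[
\cU(m,\kappa)=\{h:\ h(Y)\le m-\kappa Y^2\text{ for all }Y\}
\]
is compact. Our test function is
\[
\Phi_T(h)=\PP\big(h(Y)+\cA_T(Y)\le0\text{ for all }Y\big).
\]

Put $z_0=|\varpi|+2$ and $\Omega=\{z:\Re z>0,\ \Re z^2>z_0^2\}$. Let $\cC\subset\Omega$ consist of the two rays leaving $z_0+1$ at angles $\pm\pi/5$, oriented upwards, with the measure $dz/(2\pi\mathbf i)$. Let $B$ be a Brownian motion of variance $2$ started from $a$, and let $\tau$ be the first $Y\ge0$ with $B(Y)+h(Y)\ge0$. Define
\[
e_z(a)=e^{Tz^3/3-za},\qquad H_z(a)=\E_a\big[e^{Tz^3/3-z^2\tau-zB(\tau)};\ \tau<\infty\big].
\]

In the half-space, set $S(y)=\sgn(y)e^{-\varpi|y|}$ and $\widehat S(w)=2w/(\varpi^2-w^2)$. Define $V(z,w)=\int H_ze_w\,da$ and
\begin{align*}
K(z,w)&=\widehat S(w)V(z,w)-\widehat S(z)V(w,z)-\iint H_z(a)S(a-b)H_w(b)\,da\,db,\\
A(z,w)&=\frac{(w-z)(z+\varpi)(w+\varpi)}{4zw(z+w)} .
\end{align*}
Add to $\cC$ a point $*$ of unit mass, and extend both kernels antisymmetrically by
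\[
K(z,*)=V(z,\varpi),\qquad A(z,*)=\frac{\varpi-z}{2z}.
\]
In the full space, let $\check H_w$ be defined like $H_w$ from $Y\mapsto h(-Y)$, and set
\begin{equation}\label{eq:Vfull}
V(z,w)=\int\big(H_ze_w+e_z\check H_w-H_z\check H_w\big)\,da .
\end{equation}

\begin{proposition}\label{prop:formula}
For $0<\delta<T_{\max}$ there is $\kappa_0$ such that the following holds for every $m$, for $h\in\cU(m,\kappa_0)$ and for $T\in[\delta,T_{\max}]$. In the half-space,
\begin{equation}\label{eq:pf}
\Phi_T(h)=\sum_{k\ge0}\frac1{(2k)!}\int_{(\cC\cup\{*\})^{2k}}\Pf[A(z_i,z_j)]\,\Pf[K(z_i,z_j)] .
\end{equation}
In the full space, there is an analytic kernel $A$ depending only on $\mathsf g$, with $|A(z,w)|\le Ce^{C|z|^2+C|w|^2}$ on $\cC^2$, such that
\begin{equation}\label{eq:det}
\Phi_T(h)=\sum_{k\ge0}\frac{(-1)^k}{(k!)^2}\int_{\cC^{2k}}\det[A(z_i,w_j)]\,\det[V(z_i,w_j)] .
\end{equation}
The kernels are continuous in $(T,h)$. For fixed $m$, both series are uniform limits of finite linear combinations, with constant coefficients, of Pfaffians $\Pf[K(z_i,z_j)]$, respectively of determinants $\det[V(z_i,w_j)]$.
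\end{proposition}
\begin{proof}
When $h$ is finite at finitely many points, the formulas are rewritings of known ones, see Appendix \ref{sec:app}.

Let $h\in\cU(m,\kappa)$ with $m\ge0$, and let $\gamma>0$. On $\{\tau<\infty\}$ we have $B(\tau)\ge-m$ and $B(\tau)-\gamma\tau\ge-m-\gamma^2/(4\kappa)$. Exponential martingales give, for $z\in\Omega$,
\[
|H_z(a)|\le e^{T\Re z^3/3+m\Re z}\min\big(e^{-z_0a},\ e^{\gamma(a+m)+\gamma^3/(4\kappa)}\big).
\]
Take $\gamma=|z|+|w|+1$. On $\cC$ we have $\Re z^3\le C-c|z|^3$. So for $\kappa_0$ large in terms of $\delta$, the kernels $K$ and $V$ are bounded by $Ce^{-c|z|^3-c|w|^3}$. By Hadamard's bound, the series and integrals converge uniformly. The kernels are analytic and locally uniformly bounded, so Riemann sums also converge uniformly.

For a fixed path $B-a$, the time $\tau$ is monotone in $a$. Hence for almost every $a$ it is almost surely continuous at $a$. At such a point it is also continuous in $h$, and in $B$ for locally uniform convergence. The contribution of large $\tau$ is uniformly small, because $\Re z^2>0$. This gives the continuity of the kernels in the half-space. In the full space, pass to a subsequence along which the two halves of $h$ converge separately, and note that \eqref{eq:Vfull} sees only the larger of their two values at $0$.

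Finally, approximate $h$ by an increasing sequence of restrictions to finite sets. The left sides converge because $\cA_T$ is continuous.
\end{proof}

If two functions differ only at points where both are below $-L$, their values of $\Phi_T$ differ by at most $\PP(\sup\cA_T>L)$. Replacing $h$ by $\min(h,m'-\kappa_0Y^2)$ with $m'$ large, we see that $\Phi_T$ is continuous on every $\cU(m,\kappa)$.

\section{Approximate martingales}\label{sec:mart}

In this section $\alpha+\beta\ge1$ and, in the half-space, $\eta=\theta-\eps\varpi$. Half-space cuts start at a vertex $p_0$ of the wall.

A \emph{profile} is a function $\nu\ge0$ on a cut, supported in $|x|\le C\eps^{-3}$. Its \emph{height function} is
\[
h(Y)=\eps\big(\log\nu(p)+\mu_\theta(p)\big)
\]
at the positions $Y$ of the vertices $p$ of the cut, and $-\infty$ elsewhere. A \emph{peak} is a vertex of the cut that is later than its neighbours. To \emph{flip} a peak $p=(t,x)$, we replace it by $(t-2,x)$ and pass its mass to its neighbours, multiplied by the coefficients in \eqref{eq:rec}. This reveals the new weight $\omega_p$ and preserves $\sum\nu(p)M(p)$.

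Start from a profile supported on one even time slice, with height function $h_0$. Flip the peaks slice by slice, from right to left within each slice. Let $h_s$ be the height function when the mass has moved back by a macroscopic time $s$, so that
\[
e^{h_s(Y)/\eps}=\sum_{p'}\bar Z(p,p')\,e^{h_0(Y')/\eps}.
\]
Its law does not depend on the starting time. The aim of the section is the following result.

\begin{proposition}\label{prop:main}
In either setting, let $h_0^\eps\to h_0$ within some $\cU(m,\kappa)$. Then for all $s,T>0$,
\[
\lim_{\eps\to0}\E\,\Phi_T(h_s^\eps)=\Phi_{T+s}(h_0).
\]
\end{proposition}

\subsection{Killed random walks}
Given a profile, let $M$ now be an independent $\theta$-stationary function on its cut. Then $B=\eps\log\bar M$ is a centered random walk indexed by the cut, with variance $2$ per unit of $Y$. Kill it at each vertex $p$ with probability
\[
1-\exp(-\nu(p)M(p))=1-\exp\big(-e^{(B(p)+h(Y))/\eps}\big).
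\]
Define
\[
e_z(p,a)=\exp\Big(-za+\int_0^{\eps z}(\mu_{\theta+u}-\mu_\theta)(p)\,du\Big)=\exp\Big(-za+T\big(\tfrac{z^3}3+O(\eps)\big)-Y\big(z^2+O(\eps)\big)\Big),
\]
and $\check e_w=1/e_{-w}$. The Mellin transforms of $I_\theta$ and $J_\theta$ show that $e_z(p,B(p))$ is a martingale along every cut. For $z$ real, tilting by it makes $M$ $(\theta+\eps z)$-stationary.

Start the walk from $a$ at $p$. Let $\tau$ be the vertex where it is killed, and let $p_\infty$ be any vertex to the right of $p$ and of the support of $\nu$. Put
\[
H_z(p,a)=\E\big[e_z(\tau,B(\tau));\,\tau<\infty\big],\qquad q_z(p,a)=e_z-H_z=\E\big[e_z(p_\infty,B(p_\infty));\,\tau=\infty\big].
\]
Below, $z$ equals $z_0$ or lies in a fixed compact subset of $\Omega$, and $R\ge z_0+1$ is an upper bound for $\Re z$. Macroscopic times are bounded. Constants may depend on these choices and on $m,\kappa$. We use the norm
\[
\|F\|=\int|F(a)|\big(e^{-Ra}+e^{(z_0-1)a}\big)\,da .
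\]

\begin{lemma}\label{lem:killed}
Let $h\in\cU(m,\kappa)$ with $m\ge0$, and let $p$ be a vertex of the cut with $Y\ge-1$.
\begin{enumerate}
\item[(a)] For each $\gamma\ge-z_0$, we have $|H_z(p,a)|\le C_\gamma e_{-\gamma}(p,a)$. In particular $\|H_z(p,\cdot)\|\le C$ if $|Y|\le1$.
\item[(b)] Suppose that all the mass to the right of $p$ lies on the time slice of $p$. On $a\ge-m-3$, the functions $g_z(a)=q_z(p,a)/q_{z_0}(p,a)$ are bounded and uniformly equicontinuous, uniformly in $\eps$, $h$, $p$ and $z$.
\item[(c)] Suppose that $Y\to0$, that $T$ converges, and that the part of $h$ at or to the right of $p$ converges. Then $H_z(p,\cdot)$ converges, almost everywhere and in norm, to the corresponding function of Section \ref{sec:hit}.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At a vertex $p'$ with $Y'\ge-1$, we have $|e_z(p',b)|\le C_\gamma e_{-\gamma}(p',b)$ for $b\ge\kappa Y'^2-m-1$. For $\gamma=-z_0$ this uses $\Re z^2\ge z_0^2$, and for $\gamma>-z_0$ it uses the parabola. Optional stopping bounds the contribution of killings at such heights. At lower heights, the killing probability times $|e_z|$ is at most $Ce^{-1/(2\eps)}e_{-\gamma}$, and there are only $O(\eps^{-3})$ vertices carrying mass.

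(b) Observe the walk on the slice of $p$ only. Its steps are an affine image of $\log\Beta(\theta-\beta,\alpha+\beta)$. They have a log-concave density because $\alpha+\beta\ge1$, and this survives tilting. The ratio $\pi=q_{z_0}/e_{z_0}$ is the survival probability of the walk tilted by $e_{z_0}$, which has drift $-2z_0+o(1)$. Hence $\pi\ge c$ at heights below $-m-3$. By (a), $|q_z|/e_{z_0}\le C(1+e^{-Ra})$ everywhere.

Start the tilted walk from $a\ge-m-3$ and stop it when it first goes below $-m-3$. By log-concavity, the overshoot has bounded exponential moments given the earlier steps. So $|q_z|/e_{z_0}$ is at most $C$ times, and $\pi$ at least $c$ times, the probability of not being killed before this time. Thus $|g_z|\le C$.

For real $z$, $g_z(a)$ is a constant multiple of $\E_a[e^{-(z-z_0)B(p_\infty)}\mid\tau=\infty]$, for the tilted walk. The conditioned path has a density proportional to a product of log-concave functions of its steps and of its heights. By Holley's inequality \cite{KR}, the path $B$ is stochastically increasing in $a$, while $B-a$ is stochastically decreasing. Therefore
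\[
|\log g_z(a)-\log g_z(a')|\le|z-z_0|\,|a-a'| .
\]
The functions $z\mapsto g_z(a)-g_z(a')$ are analytic and locally uniformly bounded on $\Omega$. As $|a-a'|\to0$ they tend to zero on $(z_0,\infty)$, along any sequence of $\eps,h,p$. Vitali's theorem extends this to compact subsets of $\Omega$.

(c) Killing occurs when $B+h$ exceeds $\eps$ times the logarithm of an independent exponential variable. These thresholds tend to $0$ uniformly, in probability. Apply Donsker's theorem and the continuity of $\tau$ noted in the proof of Proposition \ref{prop:formula}. The estimates in (a) provide domination.
\end{proof}

\subsection{Exact martingales}
We work in the half-space until further notice. Write $H_z=H_z(p_0,\cdot)$ and
\[
V(z,w)=\int H_z(a)\,\check e_w(p_0,a)\,da .
\]
The symbol $\Delta$ denotes a change during one step. When a peak at position $Y$ is flipped, we put $a_*=-h(Y)$. Peaks without mass change nothing in the bulk; at the wall we allow $a_*=+\infty$.

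\emph{Bulk flips.} Let $p$ be a peak with neighbours $p_\pm$. Given $a=B(p_-)$ and $b=B(p_+)$, set
\[
k^\omega(a,b)=\exp\big(-\nu(p)[\omega M(p_-)+(1-\omega)M(p_+)]\big).
\]
After the flip, the mass coming from $p$ is survived with probability $k^{\omega_p}$. Before the flip, by Lemma \ref{lem:burke}, it is survived with probability $\E k^\omega$. Hence
\begin{equation}\label{eq:dH}
\Delta H_z(a_0)=-\iint Q(a_0,da)\,\varrho(b-a)\,(k^{\omega_p}-\E k^\omega)(a,b)\,q_z(p_+,b)\,db .
\end{equation}
Here $Q$ is the transition kernel of the killed walk from $p_0$ to $p_-$, $\varrho$ is the density of $b-a$, and $Q,q_z$ refer to the profile before the flip. In particular, $\Delta H_z$ has conditional mean zero. Also $k^\omega$ is monotone in $\omega$, because $M(p_-)<M(p_+)$.

\emph{Wall flips.} Let $p_0=(t,0)$ be a peak, $p_1=(t-1,1)$ and $p_0'=(t-2,0)$. Let $\xi=B(p_1)-B(p_0)$, and put
\[
k(a)=\exp\big(-e^{(a-a_*)/\eps}\big),\qquad\chi_w(b)=\frac{\E[e^{w\xi}k(b-\xi)]}{\E[e^{w\xi}]}.
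\]
After the flip, the mass coming from $p_0$ is survived with probability $k(B(p_1)-\zeta)$, where $\zeta=-\eps(\log\omega_{p_0}-\E\log I_\theta)$. Since $\omega_{p_0}\sim I_{\theta-\eps\varpi}$, the law of $\zeta$ is that of $\xi$ tilted by $e^{\varpi\xi}$. Thus $\E k(b-\zeta)=\chi_\varpi(b)$.

We split the flip into two steps. The \emph{deterministic step} replaces $p_0$ by $p_0'$ and multiplies the survival probability at $p_1$ by $\chi_\varpi$. The \emph{random step} replaces $\chi_\varpi(b)$ by $k(b-\zeta)$. The random step has the form \eqref{eq:dH}, with $p_-=p_0'$, $p_+=p_1$, $Q$ the identity, and $k^\omega$ monotone in $\omega$. Bulk flips will also be called random steps.

For the deterministic step, the change of variables $b=a+\xi$ gives
\begin{equation}\label{eq:dV}
\Delta V(z,w)=\int\check e_w(p_1,b)\,q_z(p_1,b)\,(\chi_w-\chi_\varpi)(b)\,db .
\end{equation}
So $V(z,\varpi)$ is a martingale. Our first use of this is an a priori bound.

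\begin{lemma}\label{lem:apriori}
There is $c>0$, depending only on $\alpha,\beta$, such that the following holds in either setting. Fix $s>0$. Uniformly over $m_0$ and $h_0\in\cU(m_0,1/s)$,
\[
\sup_{s'\le s}\sup_Y\big(h_{s'}(Y)+cY^2/s\big)-m_0
\]
is bounded above in probability as $\eps\to0$.
\end{lemma}
\begin{proof}
We may take $m_0=0$. In the full space the claim follows from Lemma \ref{lem:upper}, as sums over polynomially many vertices cost $O(\eps|\log\eps|)$. In the half-space, $V(z_0,\varpi)$ is a nonnegative martingale with bounded initial value. Killing at $p_0$ alone shows that $V(z_0,\varpi)\ge c\,e^{(z_0+\varpi)h(0)}$. By the maximal inequality, $\sup_{s'}h_{s'}(0)$ is bounded above in probability. A path contributing to $h_{s'}(Y)$ either avoids the wall or can be split at its earliest visit to it. Lemma \ref{lem:upper} applies to the part before that visit.
\end{proof}

\subsection{Random steps are nearly of rank one}
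In this subsection and the next, the height function is in $\cU(m,\kappa)$ with $m\ge0$. A quantity is \emph{negligible} if it is $O(e^{-c/\sqrt\eps})$, possibly outside an event whose probability is of that order. Terms $o(1)$ are deterministic and uniform over all steps. For a large constant $C_*$ to be fixed in Lemma \ref{lem:wall}, put
\[
U=V(z_0,R)+C_*V(z_0,1-z_0).
\]
Note that $1-z_0<\varpi<R$, and that $0\le U\le C$ by Lemma \ref{lem:killed}(a).

\begin{lemma}\label{lem:rank}
For each random step there are numbers $g_z$, bounded and known before the step, and a bounded random variable $\mathsf D\ge0$, such that up to negligible errors
\[
\|\Delta H_{z_0}\|\le\mathsf D,\qquad\|\Delta H_z-g_z\Delta H_{z_0}\|\le o(1)\,\mathsf D,\qquad\E[\mathsf D^2\mid\text{past}]\le C\Var(\Delta U\mid\text{past}).
\]
\end{lemma}
\begin{proof}
Let $\omega'$ be an independent copy of $\omega_p$, with expectation $\E'$. Define $D(a_0)$ by the integral in \eqref{eq:dH}, with $z=z_0$ and with $\E'|k^{\omega_p}-k^{\omega'}|$ in place of $k^{\omega_p}-\E k^\omega$. Put $\mathsf D=\|D\|$. The first inequality is clear. Since $k^\omega$ is monotone in $\omega$, there is no cancellation in $U(\omega_p)-U(\omega')$. So $\mathsf D\le C\,\E'|U(\omega_p)-U(\omega')|$, which gives the third inequality.

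Next we check that the region $|b-a_*|>\sqrt\eps$ contributes negligibly to the norm of \eqref{eq:dH}. For $w\in\{R,1-z_0\}$,
\[
\int\check e_w(p_0,a_0)\,Q(a_0,da)\,da_0\le\check e_w(p_-,a)\,da .
\]
Also $|q_z|\le|e_z|+Ce_{z_0}$. Since $\Re z+w\ge1$ and $a_*\ge\kappa Y^2-m$, the product of these two bounds is at most $Ce^{C|b-a_*|+C|b-a|}$. For $b<a_*-\sqrt\eps$, we have $1-k^\omega\le Ce^{(b-a_*)/\eps}$. For $b>a_*+\sqrt\eps$, the factor $k^\omega$ is doubly exponentially small unless the step $b-a$ (at the wall, $\zeta$) exceeds $(b-a_*)/2$. That has probability at most $Ce^{-c(b-a_*)/\eps}$. Both contributions are negligible.

Because we flip from right to left, Lemma \ref{lem:killed}(b) applies at $p_+$. Take $g_z=g_z(a_*)$. In the remaining region, $|q_z-g_zq_{z_0}|\le o(1)q_{z_0}$, which gives the second inequality.
\end{proof}

\subsection{The deterministic step at the wall}
Let $\ell=\eps^{1/5}$, and let $\varphi$ be a smooth even probability density on $[-1,1]$. Put $\varphi_\ell=\ell^{-1}\varphi(\cdot/\ell)$ and $S_\ell=S*\varphi_\ell$. We let convolution by $S_\ell$ act on exponentials by the rule
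\[
S_\ell*e^{-w\,\cdot}=\Big(\widehat S(w)\int\varphi_\ell(y)e^{wy}dy\Big)e^{-w\,\cdot}.
\]
This is the analytic continuation of the usual convolution. Consider functions which are an exponential plus a function of finite norm. On them, define an antisymmetric bilinear form by
\[
[F,F']=\int F\cdot(S_\ell*F')\,da\quad\text{if }\|F\|<\infty,\qquad[e^{-z\,\cdot},e^{-w\,\cdot}]=0 .
\]
The discrete kernel is
\[
K(z,w)=-[q_z(p_0,\cdot),q_w(p_0,\cdot)],\qquad K(z,*)=V(z,\varpi).
\]
Expanding $q=e-H$ gives the formula of Section \ref{sec:hit} with $S$ smoothed. By Lemma \ref{lem:killed}, $K$ is bounded, $|[F,q_w]|\le C\|F\|$, and $K$ converges to its continuous version when $h$ converges.

\begin{lemma}\label{lem:wall}
One can choose $C_*$ so that, for each deterministic step, there is $\mathsf L\ge0$ such that up to negligible errors
\[
\Delta U\le-\mathsf L,\qquad|\Delta K(z,w)|\le o(1)\,\mathsf L+o(\eps^3),\qquad\Delta K(z,*)=0 .
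\]
\end{lemma}
\begin{proof}
The last identity is \eqref{eq:dV}. In this proof $q_z$ means $q_z(p_1,\cdot)$ before the step, and $\xi'$ is an independent copy of $\xi$. As in Lemma \ref{lem:rank}, we discard negligible contributions from $|\xi|,|\xi'|>\sqrt\eps$ and from heights at distance more than $2\sqrt\eps$ from $a_*$, in integrals containing a difference of two values of $k$.

\textbf{Step 1: the drift of $U$.} Set
\[
\Gamma(b)=\E\big[|k(b-\xi)-k(b-\xi')|\,(\eps+|\xi|+|\xi'|)\big],\qquad\mathsf L=\int\Gamma(b)\,q_{z_0}(b)\,e^{(z_0-1)b}\,db .
\]
The derivative $\partial_w\chi_w(b)$ is the covariance of $\xi$ and $k(b-\xi)$ under the tilted law. Since $k(b-\xi)$ increases with $\xi$, it equals half the tilted mean of $|\xi-\xi'|\,|k(b-\xi)-k(b-\xi')|$. For $w\in[1-z_0,R]$, the tilt changes this by a bounded factor.

At $w=0$ the covariance is comparable to $\Gamma(b)$. Indeed, both are linear in the increasing function $k(b-\cdot)$, so it suffices to consider $\mathbf 1_{\xi>y}$. For $y\ge0$, both are comparable to $\E[\xi;\xi>y]$, because $\E[\xi\mid\xi>y]\ge c\eps$. The case $y<0$ is symmetric.

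Now \eqref{eq:dV} gives $\Delta V(z_0,1-z_0)\le-c\mathsf L$. Since $a_*\ge-m$, it also gives $\Delta V(z_0,R)\le C\mathsf L$. A large $C_*$ yields $\Delta U\le-\mathsf L$.

\textbf{Step 2: decomposition of $\Delta K$.} Let $P_I$ and $P_J$ be the transition operators of the free walk from $p_0$ and from $p_0'$ to $p_1$. Put $\bar q_z=\chi_\varpi q_z$ and $d(b,\xi)=k(b-\xi)-\chi_\varpi(b)$. The function at the wall is $P_J\bar q_z$ after the step. Before the step it is
\[
P_I\bar q_z+r_z,\qquad r_z(a)=\E\big[d(a+\xi,\xi)\,q_z(a+\xi)\big].
\]
Therefore
\begin{equation}\label{eq:three}
\Delta K(z,w)=\big([P_I\bar q_z,P_I\bar q_w]-[P_J\bar q_z,P_J\bar q_w]\big)+[r_z,r_w]+\big([r_z,P_I\bar q_w]-[r_w,P_I\bar q_z]\big).
\end{equation}
We will use the bounds
\[
\E[|d(b,\xi)|(\eps+|\xi|)]\le C\Gamma(b),\qquad\int\E|d(b,\xi)|\,db\le C\eps .
\]
Near $a_*$ we also have $|q_z(b)|\le Cq_{z_0}(b)\le Ce^{(z_0-1)b}$.

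Applying $P_I$ to both arguments of the form amounts to convolving $S_\ell$ with the law of $\xi-\xi'$, and likewise for $P_J$. These two laws are symmetric, and they have the same variance because $f'(\theta)=0$. So their first three moments agree. By Taylor's formula, the first term of \eqref{eq:three} is $O(\eps^4\ell^{-4})=o(\eps^3)$.

In the second term, both functions are concentrated within $O(\sqrt\eps)$ of $a_*$, and $|S_\ell(y)|\le C|y|/\ell$ for small $y$. The bounds above give $|[r_z,r_w]|\le C(\sqrt\eps/\ell)\mathsf L=o(1)\mathsf L$.

\textbf{Step 3: the cross terms.} Put $F_w=S_\ell*P_I\bar q_w$. By the definition of $\chi_\varpi$, we have $\E[d(b,\xi)e^{\varpi\xi}]=0$. Hence
\begin{align}
[r_z,P_I\bar q_w]&=\E\int d(b,\xi)\,q_z(b)\,\big(F_w(b-\xi)-e^{\varpi\xi}F_w(b)\big)\,db\notag\\
&=-\E\int d(b,\xi)\,q_z(b)\int_0^\xi e^{\varpi(\xi-y)}(F_w'+\varpi F_w)(b-y)\,dy\,db .\label{eq:cross}
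\end{align}
Now
\[
S'+\varpi S=2\delta_0-2\varpi e^{\varpi y}\mathbf 1_{y<0}.
\]
So $F_w'+\varpi F_w$ is the convolution of $P_I\bar q_w$ with a measure supported on $(-\infty,\ell]$, of bounded mass on compact sets. This convolution converges absolutely, and it agrees with the rule for exponentials since $\Re w>-\varpi$. Moreover $\bar q_w$ is negligible above $a_*+2\sqrt\eps$.

It follows that \eqref{eq:cross} involves $q_z$ and $q_w$ only within $3\ell$ of $a_*$. There, Lemma \ref{lem:killed}(b) gives $q_z=(g_z(a_*)+o(1))q_{z_0}$, and likewise for $w$. Thus
\[
[r_z,P_I\bar q_w]=g_z(a_*)\,g_w(a_*)\,[r_{z_0},P_I\bar q_{z_0}]+o(1)\,\mathsf L .
\]
The leading term is symmetric in $z$ and $w$, so it cancels in \eqref{eq:three}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Fix $0<\delta<T_{\max}$ such that all times below lie in $[\delta,T_{\max}]$. Let $\kappa_0$ be as in Proposition \ref{prop:formula}, and let $s_0=c/\kappa_0$ with $c$ from Lemma \ref{lem:apriori}. In Steps 1 and 2 we assume that $s\le s_0$ and that the $h_0^\eps$ are supported in a fixed compact set.

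\textbf{Step 1: short times in the half-space.} Start the profile at macroscopic time $T+s$ and run it down to time $T$. Fix $\vartheta>0$. Stop at the first even slice where $h\notin\cU(m-1,\kappa_0)$. By Lemma \ref{lem:apriori}, we may choose $m\ge1$ so that this happens with probability at most $\vartheta$. Passing two slices raises $\sup(h+\kappa_0Y^2)$ by $O(\eps)$ at most. So $h\in\cU(m,\kappa_0)$ up to and including the stopping time.

By Proposition \ref{prop:formula}, there is a finite linear combination $\cP(K)$ of Pfaffians which is within $\vartheta$ of $\Phi_{T'}(h)$ for all $h\in\cU(m,\kappa_0)$ and $T'\in[\delta,T_{\max}]$. By Lemma \ref{lem:killed}(c) and compactness, the same holds for the discrete kernel on even slices, with error $\vartheta+o(1)$. As $0\le\Phi\le1$, it suffices to prove that the expected total change of $\cP(K)$ is $o(1)$.

The number of steps is polynomial in $1/\eps$, so negligible errors can be ignored. The process $U$ is then a bounded supermartingale. Considering $U$ and $U^2$, Lemmas \ref{lem:rank} and \ref{lem:wall} give
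\begin{equation}\label{eq:budget}
\E\sum_{\text{deterministic steps}}\mathsf L\le C,\qquad\E\sum_{\text{random steps}}\mathsf D^2\le C .
\end{equation}
There are $O(\eps^{-3})$ deterministic steps. By Lemma \ref{lem:wall}, they contribute $o(1)$ in total.

In a random step, with $q$ evaluated at the wall before the step,
\[
\Delta K(z,w)=[\Delta H_z,q_w]-[\Delta H_w,q_z]-[\Delta H_z,\Delta H_w].
\]
The first two terms have conditional mean zero, as does $\Delta K(z,*)$. The third is $o(1)\mathsf D^2$, by Lemma \ref{lem:rank} and $[\Delta H_{z_0},\Delta H_{z_0}]=0$. Hence the part of $\Delta\cP$ that is linear in $\Delta K$ has conditional mean $o(1)\E[\mathsf D^2\mid\text{past}]$.

For the remainder, put $y_w=[\Delta H_{z_0},q_w]$, $y_*=\Delta V(z_0,\varpi)$ and $g_*=0$. Then $|y|\le C\mathsf D$ and
\[
\Delta K(z,w)=g_zy_w-g_wy_z+o(1)\,\mathsf D .
\]
A Pfaffian is an affine function along any line in an antisymmetric direction of rank two. So the polynomial
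\[
\Xi\longmapsto\cP(K+\Xi)-\cP(K)-\nabla\cP(K)\cdot\Xi
\]
vanishes at $\Xi=(g_zy_w-g_wy_z)$. Its gradient is $O(|\Xi|)$, so its value at $\Delta K$ is $o(1)\mathsf D^2$. By \eqref{eq:budget}, the random steps contribute $o(1)$.

\textbf{Step 2: short times in the full space.} Let $\check H_w$ and $\check q_w$ be defined from $\check e_w$ and the walk run to the left, killed strictly to the left of its starting vertex. The mirror image of Lemma \ref{lem:killed} applies to them. For a vertex $p$ of the cut, put
\[
V(z,w)=\int(e_z\check e_w-q_z\check q_w)(p,a)\,da .
\]
This does not depend on $p$. Indeed, start the walk from Lebesgue measure to the left of the support. Then $V$ is the integral, over paths that are killed, of $\check e_w$ at the left end times $e_z$ at the right end. By Lemma \ref{lem:burke}, $V$ is a martingale. Taking $p$ next to $x=0$ shows that it is bounded and converges to \eqref{eq:Vfull}.

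In each slice, flip the peaks with $x<0$ from left to right, and then the others from right to left. For a flip with $x\ge0$, take $p$ on the earlier slice with $x\in\{-1,0\}$. Then
\[
\Delta V(z,w)=\int\Delta H_z\,\check q_w\,da,\qquad|\check q_w|\le C(\check q_{z_0}+\check q_R).
\]
The inequality follows from Lemma \ref{lem:killed}(b) for $a\ge-m-3$. Below that height it follows from (a), since survival has probability at least $c$. Lemma \ref{lem:rank} now holds with the same proof, for the norm $\int|F|(\check q_{z_0}+\check q_R)\,da$ and the bounded martingale
\[
U=\sum_{z,w\in\{z_0,R\}}V(z,w).
\]
Thus $\Delta V(z,w)=g_z\Delta V(z_0,w)+o(1)\mathsf D$. Flips with $x<0$ are symmetric, with $p$ on the later slice at $x\in\{0,1\}$. Determinants are affine in directions of rank one, so the argument of Step 1 applies to \eqref{eq:det}, with no deterministic steps.

\textbf{Step 3: the general case.} By Lemma \ref{lem:apriori}, the height function stays in a fixed $\cU(m,\kappa)$ with probability close to one. Divide $[0,s]$ into intervals shorter than $s_0$ and use the Markov property. It then suffices to show, for $s\le s_0$, that
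\[
\E\Phi_T(h^\eps_s)-\Phi_{T+s}(h_0^\eps)\to0\quad\text{uniformly over }h_0^\eps\in\cU(m,\kappa).
\]
Split the initial profile into its parts in $|Y|\le L$ and in $|Y|>L$. Steps 1 and 2 apply to the first part, uniformly by compactness. The second part lies in $\cU(m-\kappa L^2/2,\kappa/2)$. By Lemma \ref{lem:apriori}, its evolution stays below $-L$, with probability tending to one as $L\to\infty$. The height function of a sum of two profiles is the maximum of their height functions, up to $\eps\log2$. By the last paragraph of Section \ref{sec:hit}, removing the second part changes both terms by an amount that vanishes as $L\to\infty$. \qed

\section{Return probability asymptotics}\label{sec:end}

By Lemma \ref{lem:apriori}, the height functions $h_s^\eps$ are tight. We first let $T\to0$ in Proposition \ref{prop:main}.

\begin{corollary}\label{cor:limit}
Let $h_0^\eps\to h_0$ within some $\cU(m,\kappa)$, and let $s>0$.
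\begin{enumerate}
\item In the half-space, suppose that $h_0$ is finite on a nonempty finite set and $-\infty$ elsewhere. Then for every subsequential limit $h$ of $h^\eps_s$, the value $h(0)$ has the law of $\max(h_0+\cA_s)$.
\item In the full space, $h_s^\eps$ converges in law to $\sup_{Y'}\big(h_0(Y')+\cL(Y',0;\cdot,s)\big)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Any subsequential limit $h$ satisfies $\E\Phi_T(h-r)=\Phi_{T+s}(h_0-r)$ for all $T>0$ and $r\in\R$.

In the half-space, \eqref{eq:shape} shows that as $T\to0$, $\Phi_T(h-r)$ tends to $1$ if $h(0)<r$ and to $0$ if $h(0)>r$. So
\[
\PP(h(0)<r)\le\Phi_s(h_0-r)\le\PP(h(0)\le r).
\]
The middle term is continuous in $r$, which proves (1).

In the full space the identity holds for every $\mathsf g$. So $h$ evolved by an independent landscape for a time $T$ has the law of $h_0$ evolved for a time $T+s$. By \eqref{eq:shape}, the former tends to $h$ as $T\to0$. This proves (2).
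\end{proof}

\subsection{The critical window}
\begin{proof}[Proof of Theorem \ref{thm:window}]
Here $M$ is again the distribution function of the walk. Take vertices $p_1,\dots,p_j$ at time $2n$, at distinct macroscopic positions $Y_i$. Let $\nu$ be the profile on them with $h_0(Y_i)=-r_i$. Then
\[
\Lambda:=\eps\log\sum_i\nu(p_i)M(p_i)=\max_i\big(\eps\log\bar M(p_i)-r_i\big)+O(\eps).
\]
We must show that $\Lambda$ converges in law to $\max(h_0+\cA_1)$, which has no atoms.

Run the profile down to time $0$, where $M=1$. Since $\mu_\theta(0,x)$ is a positive multiple of $x$,
\[
\Lambda\le\sup_Y\big(h^\eps_1(Y)-cY/\eps\big)+o(1).
\]
If $h_1^\eps\to h$, the right side is asymptotically at most $h(0)$. Corollary \ref{cor:limit}(1) gives the stochastic upper bound.

For the lower bound, stop at macroscopic time $\delta$, which corresponds to $t=N\asymp\delta\eps^{-3}$. Let $p$ maximize $h^\eps_{1-\delta}$ among the vertices with $x\le N^{2/3}$. By Corollary \ref{cor:limit}(1), the maximum is asymptotically at least $\max(h_0+\cA_{1-\delta})$ in law. The variable $\Lambda$ is at least this maximum plus $\eps\log\bar Z^+((0,0),p)$. The vertex $p$ depends only on later weights. By Lemma \ref{lem:lower}, the last term is at least $-C\lambda\delta^{1/3}$, with probability close to one when $\lambda$ is large. Let $\delta\to0$, and then $\lambda\to\infty$.
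\end{proof}

\subsection{The unpinned phase}
\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Fix $\eta<\theta$. By \eqref{eq:rec}, $\mathsf p_n$ increases with the weights at the wall, and $\Beta(\eta,\alpha)$ is stochastically increasing in $\eta$. For any $\varpi$ and large $n$, we have $\eta<\theta-\eps\varpi$. Theorem \ref{thm:window} with $\varpi\to+\infty$ gives
\[
\liminf_{n\to\infty}\PP\big(\eps\log\bar M(2n,0)\le r\big)\ge\GSE(r).
\]

For the opposite inequality we use only paths that avoid the wall. Fix a small $\delta>0$. Let $d=c\delta^{2/3}$, with $c$ small enough that Lemma \ref{lem:lower} covers durations $\delta$ and positions in $[0,2d]$. Let $p'$ be the vertex at $(T,Y)=(1-\delta,d)$. Consider full-space paths to $p'$ which start at time $\delta$ in $[d,2d]$, and which lie in $Y\ge d$ at $N+1$ equally spaced times from $\delta$ to $1-\delta$. Let $\Lambda_N$ be $\eps$ times the logarithm of their total normalized weight.

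Apply Corollary \ref{cor:limit}(2) $N$ times. Restriction to a closed interval is continuous at continuous height functions. So $\Lambda_N$ converges in law to $\Lambda_N^\cL$, the last passage value in $\cL$ under the same constraints.

Next compare with exponential last passage percolation, which converges to $\cL$ \cite{DV}. Its passage time from $(\delta,d)$ to $(1-\delta,d)$ within the half-plane $Y\ge d$ is a half-space passage time with rate $1$ on the diagonal. After scaling it converges to $(1-2\delta)^{1/3}$ times a GSE variable \cite[Theorem 1.3]{BBCS}. Its geodesic is tight \cite[Theorem 1.10]{DZ} and satisfies our constraints. Hence, for every $N$,
\begin{equation}\label{eq:gse}
\PP(\Lambda_N^\cL\le r)\le\GSE\big(r(1-2\delta)^{-1/3}\big).
\end{equation}

A path counted in $\Lambda_N$ that touches the wall contains a piece going from $Y=0$ to $Y=d$ in time at most $1/N$. The pieces before and after it have endpoints in $[0,2d]$, so they contribute at most $O(1)$ by Lemma \ref{lem:upper}. Apply \eqref{eq:tilt} with $\gamma=\sqrt N$ to the middle piece. It contributes at most $O(N^{1/4})-2d\sqrt N$, in probability. This tends to $-\infty$ as $N\to\infty$. In view of \eqref{eq:gse}, such paths carry at most half of the total weight, with probability close to one for large $N$.

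So there is a vertex $p$ at time $\delta$, with $Y\in[d,2d]$, such that $\eps\log\bar Z^+(p,p')\ge\Lambda_N-o(1)$. It depends only on weights after time $\delta$. Finally,
\[
\bar M(2n,0)\ge\bar Z^+((0,0),p)\,\bar Z^+(p,p')\,\bar Z^+(p',(2n,0)).
\]
By Lemma \ref{lem:lower}, the two outer factors cost $O(\delta^{1/3})$ in probability, on the macroscopic scale. Let $n\to\infty$, then $N\to\infty$, then $\delta\to0$. We obtain $\limsup\PP(\eps\log\bar M(2n,0)\le r)\le\GSE(r)$.
\end{proof}

\appendix
\section{Fredholm Pfaffians and hitting times}\label{sec:app}

We derive \eqref{eq:pf} and \eqref{eq:det} when $h$ is finite at finitely many points.

\emph{Half-space.} Let $h$ be finite at $Y_1<\dots<Y_j$, and let $\mathbb X=\bigcup_i\{Y_i\}\times(-h(Y_i),\infty)$. On $\mathbb X$, define
\begin{gather*}
e_z(Y,b)=e^{Tz^3/3-Yz^2-zb},\qquad\check e_z(Y,b)=e^{Tz^3/3+Yz^2-zb},\\
G(Y,b;Y',b')=\mathbf 1_{Y<Y'}\,e^{(Y'-Y)\partial^2}(b,b'),\qquad P(a;Y,b)=e^{Y\partial^2}(a,b).
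\end{gather*}
Put $E(z)=(e_z,\widehat S(z)\check e_z)$ for $z\in\cC$, and $E(*)=(0,\check e_\varpi)$. Let $S$ also denote the operator with kernel $S(a-b)$.

By \cite[Theorem 1.7]{BBCS}, $\Phi_T(h)$ is the Fredholm Pfaffian on $L^2(\mathbb X)$ of
\begin{equation}\label{eq:cross-kernel}
\mathsf M+\iint_{(\cC\cup\{*\})^2}A(z,w)\,E(z)^{\mathsf T}E(w),\qquad\mathsf M=\begin{pmatrix}0&\Id+G\\-(\Id+G)^{\mathsf T}&P^{\mathsf T}SP\end{pmatrix}.
\end{equation}
For $T=1$, this is $J-K^{\rm cross}$ with $K^{\rm cross}$ as in \cite[Definition 1.2]{DY}. To match the two, subtract $Y^2$ from the heights, shift the integration variables by the positions, reflect the contours that open to the left, and conjugate. The terms containing $*$ are the residue at $\varpi$ in $I_{12}$ and the first two terms of $R_{22}$. The third term of $R_{22}$ gives $-P^{\mathsf T}SP$, together with a residue that cancels the one obtained by moving the contour in the first term to $\cC$. Other values of $T$ follow from the scaling invariance of \cite{DZ}.

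For finite antisymmetric matrices, the minor summation formula reads
\[
\Pf(\mathsf M+E^{\mathsf T}AE)=\Pf(\mathsf M)\sum_{|\mathcal I|\text{ even}}\Pf(A_{\mathcal I})\,\Pf\big((-E\mathsf M^{-1}E^{\mathsf T})_{\mathcal I}\big).
\]
To apply it to \eqref{eq:cross-kernel}, multiply the first components at $Y_i$ by $e^{c_ib}$ and the second by $e^{-c_ib}$, where $z_0-1<c_1<\dots<c_j<z_0$. All kernels then decay exponentially on $\mathbb X$. Hadamard's bound allows us to approximate every integral by a finite sum.

Since $G$ is nilpotent, $\Pf(\mathsf M)=1$. With $\mathsf N=(\Id+G)^{-1}$,
\[
\mathsf M^{-1}=\begin{pmatrix}\mathsf N^{\mathsf T}P^{\mathsf T}SP\,\mathsf N&-\mathsf N^{\mathsf T}\\ \mathsf N&0\end{pmatrix}.
\]
Decomposing a Brownian path at its first visit to $\mathbb X$ shows that $P\mathsf N(a;\cdot)$ is the law of that visit. Therefore $P\mathsf Ne_z=H_z$ and $\langle\mathsf Ne_z,\check e_w\rangle=V(z,w)$. Substituting, we find $-E\mathsf M^{-1}E^{\mathsf T}=K$, which proves \eqref{eq:pf}.

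As a check, suppose that $h(0)=-r$, that $h=-\infty$ elsewhere, and that $T=1$. Then
\[
K(z,w)=\frac{(w-z)\,e^{z^3/3+w^3/3-r(z+w)}}{(z+w)(\varpi-z)(\varpi-w)} .
\]
For $\varpi>1$, Schur's Pfaffian identity turns \eqref{eq:pf} into
\[
\sum_{k\ge0}\frac1{(2k)!}\int\det\Big[\frac1{z_i+z_j}\Big]_{i,j=1}^{2k}\prod_{i=1}^{2k}\frac{\varpi+z_i}{\varpi-z_i}\,e^{z_i^3/3-rz_i}\,\frac{dz_i}{2\pi\mathbf i},
\]
with rays leaving the point $1$. As $\varpi\to\infty$, this tends to the even part of the expansion of $\det(\Id+\mathcal B_r)$, which is $\GSE(r)$.

\emph{Full space.} Now build $\mathbb X$ and $G$ from $\mathsf g$. The evolution of $h$ by $\cL$ is the KPZ fixed point \cite{NQR2}. Write the Airy functions in its extended kernel \cite[Section 4]{MQR} as integrals over $\cC$. This gives $\Phi_T(h)=\det(\Id+G-\mathsf K)_{L^2(\mathbb X)}$, where
\[
\mathsf K(Y,b;Y',b')=\iint_{\cC^2}V(z,w)\,e^{-Yw^2-wb}\,e^{Y'z^2-zb'} .
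\]
Multiply by $\mathsf N$, which has determinant one, and use the Cauchy--Binet formula. We obtain \eqref{eq:det} with
\[
A(z,w)=\big\langle e^{Yz^2-zb},\ \mathsf N\,e^{-Yw^2-wb}\big\rangle .
\]
This is a finite sum of Gaussian integrals, bounded by $Ce^{C|z|^2+C|w|^2}$.

\end{document}
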